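\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\WM}{\mathrm{WM}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cr}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\frakl}{\mathfrak{l}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
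\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\setenumerate[0]{label=\arabic*.,ref=\arabic*}

\title{Adjoint Selmer groups and the weight--monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Deligne's weight--monodromy conjecture in mixed characteristic, and its $p$-adic analogue for varieties over number fields, follow from the vanishing of the geometric Bloch--Kato Selmer group of the adjoint of every irreducible Galois representation of geometric origin. More precisely, from one counterexample to weight--monodromy we construct irreducible orthogonal representations of $\Gal(\Qbar/\Q)$ of geometric origin, of unbounded dimension $n$, whose adjoint Selmer groups have dimension at least a constant times $n^2$. We also show that weight--monodromy is equivalent to the smoothness of local deformation rings at all points coming from irreducible representations of geometric origin. We prove no new case of either conjecture.
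\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Fix a prime $p$, and let $K$ be a number field. We say that a semisimple $\Qbar_p$-representation $V$ of $G_K$ is of \emph{geometric origin} and weight $w$ if each of its irreducible summands is a subquotient of some $H^i(X_{\overline K},\Qbar_p)(j)$, with $X$ smooth and projective over $K$ and $i-2j=w$. If $S$ is a finite set of finite places containing those above $p$ and those where $V$ ramifies, we have the Selmer groups
\[ H^1_f(K(S)/K,V)\subseteq H^1_g(K(S)/K,V) \]
of Bloch and Kato \cite{BK}. Classes in the larger group are required only to be de Rham above $p$. Both groups should vanish in weight zero, and in particular one expects:
\begin{equation}\label{eqn:conj}\tag{$\ast$}
H^1_g(K(S)/K,\ad(\rho))=0\quad\text{for every $K$ and every irreducible $\rho$ of geometric origin.}
\end{equation}
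In other words, $\rho$ should have no nontrivial first order deformation that is finitely ramified and de Rham.

The first cases of \eqref{eqn:conj} in dimension two are due to Flach \cite{Flach}, Wiles \cite{Wiles} and Kisin \cite{KisinGeo}. Allen \cite{Allen} proved its polarized form in any dimension, for representations attached to regular algebraic cusp forms and with adequate residual image. Newton--Thorne \cite{NT} and Thorne \cite{Thorne} replaced the residual hypothesis by conditions on $\rho$ itself. Following A'Campo \cite{ACampo}, A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} have recently treated the whole adjoint representation over a CM field, assuming that $\rho$ is regular algebraic automorphic, has enormous image, and is pure at every finite place.

What one would really like is \eqref{eqn:conj} itself, with no automorphy or regularity hypothesis. We have not been able to prove this, and the present paper falls short of that goal: it contains no new case of \eqref{eqn:conj}. We prove instead that \eqref{eqn:conj}, and even a very weak form of its polarized case, implies the weight--monodromy conjecture.

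For a prime $\ell$, possibly equal to $p$, consider the following statement.
\begin{itemize}[leftmargin=5.5em]
\item[$\WM(p,\ell)$:] For every smooth projective variety $X$ over a number field $K$, every place $v|\ell$ of $K$ and every $i$, the Weil--Deligne representation of $H^i(X_{\overline K},\Qbar_p)$ at $v$ is pure of weight $i$.
\end{itemize}
For $\ell\ne p$ this is Deligne's conjecture \cite{Deligne}, and for $\ell=p$ it is the analogue proposed by Jannsen \cite{Jannsen}. For $\ell\neq p$, purity is known for surfaces \cite{RZ,deJong}, for complete intersections in toric varieties \cite{Scholze}, and for some other classes such as hyper-K\"ahler varieties \cite{IZ}. It is open in general from dimension three on.

For an orthogonal representation $\rho$, let $\so(\rho)\cong\bigwedge^2\rho$ be the Lie algebra of the orthogonal group with the adjoint Galois action. It is a direct summand of $\ad(\rho)$.

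\begin{mainthm}\label{thm:A}
Assume that $\WM(p,\ell)$ fails for some prime $\ell$. Then there is a constant $C>0$ such that, for infinitely many $n$, there is an irreducible representation
\[ \rho: G_\Q\longrightarrow \Or_n(\Qbar_p) \]
of geometric origin satisfying
\[ \dim H^1_g(\Q(S)/\Q,\so(\rho))\ge Cn^2, \]
where $S$ consists of $p$ and the primes at which $\rho$ ramifies.
\end{mainthm}

The group in Theorem~\ref{thm:A} is the one whose vanishing is proved, under automorphy and adequacy hypotheses, in the orthogonal case of \cite[Theorem~B]{Allen}. So any bound of the form $o(n^2)$ for its dimension, valid for all irreducible orthogonal $\rho$ of geometric origin, would imply $\WM(p,\ell)$ for all $\ell$. For $\ell\ne p$ it would imply Deligne's conjecture for all smooth projective varieties over finite extensions of $\Q_\ell$ (see \ref{cor:local}).

As a consequence, we can say exactly how \eqref{eqn:conj} differs from the more usual conjecture for $H^1_f$.

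\begin{mainthm}\label{thm:B}
The following are equivalent.
\begin{enumerate}
\item The statement \eqref{eqn:conj} holds.
\item The statement \eqref{eqn:conj} holds with $H^1_f$ in place of $H^1_g$, and $\WM(p,\ell)$ holds for every $\ell$.
\end{enumerate}
\end{mainthm}

The patching arguments of \cite{Allen} and \cite{AHTW} need $\rho$ to define a smooth point on each local deformation ring. By \cite[Proposition~1.2.2 and Theorem~D]{Allen}, this happens precisely when its Weil--Deligne representation $D$ is \emph{generic}, that is, when $\Hom(D,D(1))=0$. For a single representation this is much weaker than purity, even if one asks for it over all finite extensions; see the example in \cite[\S1.2]{Allen}. The difference disappears when one considers all representations of geometric origin together.

\begin{mainthm}\label{thm:C}
For any prime $\ell$, the following are equivalent.
\begin{enumerate}
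\item\label{C:WM} $\WM(p,\ell)$ holds.
\item\label{C:generic} For every irreducible representation $\rho$ of $G_\Q$ of geometric origin, $\WD(\rho|_{G_{\Q_\ell}})$ is generic.
\item\label{C:smooth} For every such $\rho$, the restriction $\rho|_{G_{\Q_\ell}}$ defines a smooth point on the generic fibre of its framed deformation ring if $\ell\ne p$, and of its potentially semistable framed deformation ring if $\ell=p$.
\end{enumerate}
\end{mainthm}

It is well known that purity implies genericity and the equality $H^1_f=H^1_g$. The link between weight--monodromy and the vanishing of local Galois cohomology goes back to Jannsen \cite{Jannsen}. The content of our theorems is the passage in the other direction, from the adjoint of an irreducible representation.

There are three obstacles to this. First, an impure Weil--Deligne representation is usually generic, because a map $D\to D(1)$ requires a vector of weight exactly $2$ in $\ad(D)$ that is killed by the monodromy operator. We produce such a vector by tensoring with a symmetric power of a Tate curve. Second, its Frobenius eigenvalue must be exactly the order of the residue field, whereas we only know that it is a Weil number. We correct it with an algebraic Hecke character, as in Honda's construction of abelian varieties with prescribed Frobenius \cite{Honda}. Third, for irregular Hodge--Tate weights the Selmer problem has very negative Euler characteristic, so local classes need not globalize. We choose the Hecke character to have widely spaced weights, which makes the Euler characteristic of the relevant summands zero. Tensoring with the induction of such a character is a device borrowed from Harris \cite{Harris}. The representations we obtain are induced and are not Hodge--Tate regular, so the vanishing theorems quoted above do not apply to them.

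\subsection*{Outline}
In \S\ref{sec:local} we collect what we need about Weil--Deligne representations and deal with the first obstacle (\ref{lem:line}). In \S\ref{sec:global} we replace a counterexample to $\WM(p,\ell)$ by an orthogonal one that stays irreducible over every number field (\ref{prop:seed}), construct the Hecke characters (\ref{prop:honda} and \ref{prop:spread}), and bound Selmer groups from below (\ref{lem:lower}). These are combined in \S\ref{sec:main}.

\section*{Notation and conventions}

Number fields are subfields of a fixed $\Qbar$, and we write $G_K$ for the absolute Galois group of a field $K$. For a number field $K$, we let $K(S)$ be its maximal extension unramified outside $S$ and the infinite places. CM fields are totally imaginary, and $c$ denotes their complex conjugation. We fix embeddings $\Qbar\hookrightarrow\Qbar_p$ and $\Qbar\hookrightarrow\Qbar_\ell$. The second gives every number field a \emph{distinguished place} above $\ell$.

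Galois representations are continuous and have coefficients in $\Qbar_p$, and all dimensions are over $\Qbar_p$. Cohomology is computed from a model over a finite extension of $\Q_p$. A representation is \emph{strongly irreducible} if it is irreducible on every open subgroup, and \emph{orthogonal} if it preserves a nondegenerate symmetric bilinear form.

We use the normalizations of \cite{Allen}. Frobenius elements are geometric and correspond to uniformizers under the Artin map, $p$-adic Hodge theory is covariant, and $\Qbar_p(1)$ has Hodge--Tate weight $-1$. A \emph{Weil $q$-number of weight} $i\in\Z$ is an element of $\Qbar$ that is a unit at all primes not dividing $q$ and has all its complex absolute values equal to $q^{i/2}$.

\section{Local theory}\label{sec:local}

In this section $M$ is a finite extension of $\Q_\ell$, with Weil group $W_M$ and residue field of order $q$. We allow $\ell=p$.

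\subsection{Weil--Deligne representations}\label{sec:WD}

\subsubsection{}\label{sec:pure}
A Weil--Deligne representation $D$ of $W_M$ is \emph{mixed} if the eigenvalues of a Frobenius lift are Weil $q$-numbers. In that case $D=\bigoplus_i D_i$, where $D_i$ is the sum of the generalized eigenspaces of weight $i$, and the monodromy operator $N$ maps $D_i$ to $D_{i-2}$. We say that $D$ is \emph{pure of weight} $w$ if $N^j:D_{w+j}\to D_{w-j}$ is bijective for all $j\ge0$.

Purity is insensitive to Frobenius semisimplification and to finite extension of $M$. Tensor products and duals of pure representations are pure of the expected weights. Direct summands and extensions of representations that are pure of weight $w$ are again pure of weight $w$. See \cite[\S1.6]{WeilII} and \cite[\S1]{TY}.

Let $\unr(\alpha)$ be the unramified character sending Frobenius to $\alpha$, so that $D(1)=D\otimes\unr(q^{-1})$. Let $\Sp_a$ be the representation with basis $e_0,\dots,e_{a-1}$, where $W_M$ acts on $e_i$ by $\unr(q^{-i})$, and $Ne_i=e_{i+1}$ with $e_a=0$. It is pure of weight $1-a$, and the Clebsch--Gordan formula reads
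\begin{equation}\label{eqn:CG}
\Sp_a\otimes\Sp_a\cong\bigoplus_{i=0}^{a-1}\Sp_{2a-1-2i}(i).
\end{equation}
After a finite extension of $M$, inertia acts trivially on $D$. The Frobenius semisimplification of $D$ is then a direct sum of representations $\unr(\alpha)\otimes\Sp_a$, each of which is pure if $D$ is mixed.

Part \ref{pure:sub} of the next lemma is a variant of \cite[Lemma~1.7]{TY}.

\begin{lem}\label{lem:pure}
Let $D$ be a mixed Weil--Deligne representation.
\begin{enumerate}
\item\label{pure:sub} If $D$ is pure of weight $w$, and $D'\subseteq D$ is a subrepresentation whose determinant has weight $w\dim D'$, then $D'$ and $D/D'$ are pure of weight $w$.
\item\label{pure:ad} If $D\otimes D^\vee$ is pure of weight $0$, then $D$ is pure of some weight.
\end{enumerate}
\end{lem}

\begin{proof}
In part \ref{pure:sub}, the map $N^j:D'_{w+j}\to D'_{w-j}$ is injective for each $j>0$. The hypothesis on the determinant says that
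\[ \sum_{j>0}j(\dim D'_{w+j}-\dim D'_{w-j})=0. \]
So all these maps are bijective, and hence so are the induced maps on $D/D'$.

In part \ref{pure:ad}, we may assume that $D$ is a direct sum of nonzero pure representations, say of weights $w_1,\dots,w_k$. Then $D\otimes D^\vee$ has a nonzero direct summand that is pure of weight $w_i-w_j$ for each $i,j$. So the $w_i$ are all equal.
\end{proof}

\begin{lem}\label{lem:line}
Let $D$ be mixed and self-dual, and assume that it is not pure of weight $0$. Then there are an integer $b\ge1$, a finite extension $M'/M$, and an unramified character $\xi$ of $W_{M'}$, pure of weight $0$, with the following property. If $D^\sharp=D\otimes\Sp_{2b+1}(-b)$, there is an embedding
\[ \xi(-1)\hookrightarrow (D^\sharp\otimes D^\sharp)|_{W_{M'}} \]
of Weil--Deligne representations.
\end{lem}

\begin{proof}
Replacing $M$ by a finite extension, assume that inertia acts trivially on $D$. It suffices to find an eigenvalue of weight $2$ for Frobenius on the kernel of $N$ in $D^\sharp\otimes D^\sharp$, since any corresponding eigenvector spans a subrepresentation of the required form. These eigenvalues do not change under Frobenius semisimplification, so we may assume that $D$ is Frobenius semisimple.

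By hypothesis, $D$ has a direct summand $\unr(\alpha)\otimes\Sp_a$ that is pure of some weight $b\ne0$. By self-duality we may take $b\ge1$. The term $i=a-1$ of \eqref{eqn:CG} shows that $D\otimes D$ has a one-dimensional direct summand of weight $2b$.

Now apply \eqref{eqn:CG} with $2b+1$ in place of $a$. The term $i=b+1$ shows that the tensor square of $\Sp_{2b+1}(-b)$ contains $\Sp_{2b-1}(1-b)$. The kernel of $N$ in the latter is $\unr(q^{1-b})$, which has weight $2-2b$. The tensor product of the two lines we have found is killed by $N$ and has weight $2$.
\end{proof}

\subsection{Local Selmer groups}\label{sec:localSel}

Let $W$ be a representation of $G_M$, assumed de Rham if $\ell=p$. Set
\[ \delta(W)=\dim\Hom\big(\mathbf 1,\WD(W^\vee(1))\big), \]
the homomorphisms being those of Weil--Deligne representations. Thus $\WD(\rho)$ is generic if and only if $\delta(\ad(\rho))=0$. If $\ell=p$, let $t(W)=\dim D_{\dR}(W)/\Fil^0$. This is the number of negative Hodge--Tate weights of $W$, summed over the embeddings of $M$ in $\Qbar_p$. If $\ell\ne p$, let $t(W)=0$, let $H^1_g(M,W)=H^1(M,W)$, and let $H^1_f(M,W)$ be the subspace of unramified classes.

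\begin{lem}\label{lem:localdim}
We have
\begin{align*}
\dim H^1_f(M,W)&=\dim H^0(M,W)+t(W),\\
\dim H^1_g(M,W)&=\dim H^0(M,W)+t(W)+\delta(W).
\end{align*}
If $\WD(W)$ is pure of weight $0$, then $\delta(W)=0$.
\end{lem}

\begin{proof}
If $\ell\ne p$, then $\delta(W)=\dim H^0(M,W^\vee(1))$. The first formula is standard, and the second follows from local duality and the local Euler characteristic formula. If $\ell=p$, then $\delta(W)=\dim D_{\cris}(W^\vee(1))^{\varphi=1}$, and both formulas follow from \cite[Proposition~3.8 and Corollary~3.8.4]{BK}.

If $\WD(W)$ is pure of weight $0$, then $\WD(W^\vee(1))$ is pure of weight $-2$. So $N^2$ is injective on its part of weight $0$, and $\delta(W)=0$.
\end{proof}

\section{Global theory}\label{sec:global}

\subsection{Representations of geometric origin}\label{sec:geom}

\subsubsection{}\label{sec:facts}
We use the following standard facts.
\begin{enumerate}[label=(\alph*),ref=(\alph*)]
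\item Representations of geometric origin are closed under tensor products, duals, subrepresentations, and restriction and induction along finite extensions. This follows from the K\"unneth formula, Poincar\'e duality, and the semisimplicity of tensor products of semisimple representations in characteristic zero.
\item They are de Rham above $p$, and their Weil--Deligne representations at all finite places are mixed. By \cite{deJong} it is enough to know this for varieties with semistable reduction, where it follows from the weight spectral sequences of \cite{RZ} and \cite{Mokrane} and the comparison theorem of \cite{Tsuji}.
\item\label{fact:char} The characters of geometric origin are exactly those attached to algebraic Hecke characters; see \cite[Chapter~III]{Serre} and \cite[Chapter~I, \S4]{Schappacher}. If such a character has weight $w$, then its Weil--Deligne representation is pure of weight $w$ at every finite place.
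\end{enumerate}
We say that a representation of geometric origin and weight $w$ is \emph{pure at} $v$ if its Weil--Deligne representation at $v$ is pure of weight $w$.

\begin{lem}\label{lem:irred}
If $\WM(p,\ell)$ holds, then every representation of geometric origin is pure at every place above $\ell$. If $\WM(p,\ell)$ fails, then some irreducible representation of $G_\Q$ of geometric origin is not pure at $\ell$.
\end{lem}

\begin{proof}
If $V$ is a subquotient of $H^i(X_{\overline K},\Qbar_p)$, then $\det V$ is pure of weight $i\dim V$ at every place, by \ref{sec:facts}\ref{fact:char}. The first claim follows by applying part \ref{pure:sub} of \ref{lem:pure} along a Jordan--H\"older filtration.

For the second, take a counterexample $X/K$ and regard it as a scheme over $\Q$. Its cohomology is the induction to $G_\Q$ of the original one, and so is not pure at $\ell$ in some degree. Since purity of a fixed weight is preserved by extensions, one of the irreducible constituents is not pure at $\ell$.
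\end{proof}

\begin{lem}\label{lem:cartan}
If $\WM(p,\ell)$ fails, then there is a strongly irreducible orthogonal representation $U$ of $G_\Q$, of geometric origin and weight $0$, that is not pure at $\ell$.
\end{lem}

\begin{proof}
Let $V$ be the representation given by \ref{lem:irred}, and let $w$ be its weight. Let $H$ be the identity component of the Zariski closure of its image. This is a reductive group. Let $H^{\ad}$ be its adjoint group, and let $\frakg\subseteq\ad(V)$ be the Lie algebra of its derived group. Then $G_\Q$ acts on $\frakg$ by Lie algebra automorphisms.

Let $d$ be the common dimension of the nilradicals $\frakn$ of the Borel subalgebras of $\frakg$. Define $U\subseteq\bigwedge^d\frakg$ to be the span of all the lines $\bigwedge^d\frakn$. It is stable under $G_\Q$, so it is of geometric origin and weight $0$. The group $H^{\ad}$ permutes these lines transitively, and each is a highest weight line. So $U$ is the irreducible representation of $H^{\ad}$ whose highest weight is the sum of the positive roots. In particular $U$ is strongly irreducible. It is nontrivial on each simple factor of $H^{\ad}$, and hence is a faithful representation of $H^{\ad}$.

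The Killing form induces a $G_\Q$-invariant symmetric form on $\bigwedge^d\frakg$, which pairs the lines attached to opposite Borel subalgebras nontrivially. Its restriction to $U$ is therefore nonzero, and so nondegenerate.

Suppose that $U$ is pure at $\ell$. Let $G_K$ be the preimage of $H$ in $G_\Q$, let $v|\ell$ be a place of $K$, and let $V'$ be an irreducible summand of $V|_{G_K}$. Then $\ad(V')$ is a representation of $H^{\ad}$. Since $U$ is faithful and self-dual, each irreducible summand of $\ad(V')$ is a direct summand of a tensor power of $U$. So $\ad(V')$ is pure at $v$. By part \ref{pure:ad} of \ref{lem:pure}, the Weil--Deligne representation of $V'$ at $v$ is pure of some weight, and \ref{sec:facts}\ref{fact:char} applied to $\det V'$ shows that this weight is $w$. As this holds for every $V'$, the representation $V$ is pure at $\ell$. This is a contradiction.
\end{proof}

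\begin{prop}\label{prop:seed}
Assume that $\WM(p,\ell)$ fails. Then there are
\begin{itemize}
\item a strongly irreducible orthogonal representation $\rho_0$ of $G_\Q$ of geometric origin and weight $0$,
\item a finite extension $M$ of $\Q_\ell$ in $\Qbar_\ell$, and
\item an unramified character $\xi$ of $W_M$, pure of weight $0$,
\end{itemize}
such that $\xi(-1)$ embeds in $\WD((\rho_0\otimes\rho_0)|_{G_M})$.
\end{prop}

\begin{proof}
Let $U$ be as in \ref{lem:cartan}. Applying \ref{lem:line} to $D=\WD(U|_{G_{\Q_\ell}})$ gives an integer $b\geq 1$, a field $M$ and a character $\xi$. Choose a prime $\ell'\notin\{p,\ell\}$ at which $U$ is unramified. The elliptic curve
\[ E: y^2+xy=x^3+\ell\ell' \]
has split multiplicative reduction at $\ell$ and at $\ell'$. Let $V_E$ be its Tate module with coefficients in $\Qbar_p$, and put
\[ U'=(\Sym^{2b}V_E)(-b),\qquad \rho_0=U\otimes U'. \]
Both $U'$ and $\rho_0$ are orthogonal, of geometric origin and of weight $0$. By Tate uniformization, the Weil--Deligne representation of $U'$ at $\ell$ is $\Sp_{2b+1}(-b)$. So that of $\rho_0$ is $D^\sharp$, and \ref{lem:line} provides the embedding.

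It remains to check strong irreducibility. Let $H_U$, $H_{U'}$ and $H'$ be the identity components of the Zariski closures of the images of $G_\Q$ on $U$, $U'$ and $U\oplus U'$. Since $E$ has no complex multiplication, $H_{U'}=\PGL_2$ by \cite[Chapter~IV]{Serre}. The subgroup $H'\subseteq H_U\times\PGL_2$ surjects onto both factors, so its intersection with $1\times\PGL_2$ is normal in $\PGL_2$. Inertia at $\ell'$ supplies a nontrivial unipotent element of this intersection. Therefore $H'=H_U\times\PGL_2$, and this group acts irreducibly on $U\otimes U'$.
\end{proof}

\subsection{Hecke characters}\label{sec:hecke}

\subsubsection{}\label{sec:types}
Let $F$ be a CM field that is Galois over $\Q$, with group $G$. Then $c$ is central in $G$. A \emph{type} is an element $a=\sum_g a_g g$ of $\Z[G]$ with $ca=-a$. If $x$ is an element of $F^\times$ or a fractional ideal of $F$, we write $x^a=\prod_g g(x)^{a_g}$.

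For every type $a$ there is a character $\chi:\A_F^\times\to\Qbar^\times$ with open kernel such that $\chi(x)=x^a$ for $x\in F^\times$; see \cite{Weil} and \cite[Chapter~II]{Serre}. It determines a character $\psi:G_F\to\Qbar_p^\times$ of geometric origin and weight $0$. The Hodge--Tate weight of $\psi$ at the embedding $g:F\to\Qbar\subset\Qbar_p$ is $a_g$. For every finite place $v$, the character $\WD(\psi|_{G_{F_v}})$ corresponds to $\chi_v=\chi|_{F_v^\times}$ under the Artin map. We say that $\psi$ has type $a$.

For $h\in G$ with lift $\tilde h\in G_\Q$, put $\psi^h(\sigma)=\psi(\tilde h^{-1}\sigma\tilde h)$. This character has type $ah^{-1}$, so its Hodge--Tate weight at $g$ is $a_{gh}$. We call $\psi$ \emph{anticyclotomic} if it has some type and $\psi\psi^c=1$. If $\psi$ has type $a$, then $\psi/\psi^c$ is anticyclotomic of type $2a$. The restriction of an anticyclotomic character to a larger Galois CM field is anticyclotomic.

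\begin{lem}\label{lem:value}
Let $\psi$ have type $a$, and let $\frakl$ be the prime ideal of a finite place $v$ of $F$. Suppose that $\frakl^a=(\gamma)$, where $\gamma\,c(\gamma)=1$. Then $\WD(\psi|_{G_{F_v}})\cdot\unr(\gamma)^{-1}$ has finite order.
\end{lem}

\begin{proof}
Write $\frakl^k=(x)$ with $k\geq1$, and let $\varpi$ be a uniformizer at $v$. The character $\chi$ is trivial at the infinite places and has finite order on the product of the local unit groups. Hence $\chi_v(\varpi)^k$ and $\chi(x)=x^a$ agree up to a root of unity. The quotient $x^a/\gamma^k$ is a unit with all complex absolute values equal to $1$, so it is a root of unity as well. Thus $\chi_v(\varpi)/\gamma$ is a root of unity.
\end{proof}

\begin{prop}\label{prop:honda}
Let $M$ be a finite extension of $\Q_\ell$ in $\Qbar_\ell$, and let $\xi$ be an unramified character of $W_M$ that is pure of weight $0$. Then there are a Galois CM field $F_1$, with distinguished place $v_1$, and an anticyclotomic character $\psi_1$ of $G_{F_1}$, such that
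\[ F_{1,v_1}\supseteq M,\qquad [F_{1,v_1}:\Q_\ell]\ge3,\qquad \WD(\psi_1^2|_{G_{F_{1,v_1}}})=\xi|_{W_{F_{1,v_1}}}. \]
\end{prop}

\begin{proof}
By Krasner's lemma and weak approximation, every finite extension of $\Q_\ell$ is a completion of a totally real field. Taking Galois closures and composita, we see that any Galois CM field is contained in another whose distinguished completion contains a prescribed finite extension of $\Q_\ell$.

Write $\xi=\unr(\gamma^4)$. Then $\gamma$ is a Weil number of weight $0$. Under any complex embedding, the conjugate of $\gamma$ is $\gamma^{-1}$, so $\Q(\gamma)$ is $\Q$ or a CM field. Choose a Galois CM field $F_0$ that contains $\gamma$ and whose distinguished completion $M_0$ contains $M$. Let $\frakl$ be its distinguished prime, and let $f$ be the residue degree of $M_0/M$.

The ideal $(\gamma^f)$ is supported above $\ell$ and is inverted by $c$, so it has the form $\mathfrak a/c(\mathfrak a)$ with $\mathfrak a$ supported above $\ell$. Since $\Gal(F_0/\Q)$ is transitive on the primes above $\ell$, it follows that $(\gamma^f)=\frakl^a$ for some type $a$. Let $\psi_0$ be anticyclotomic of type $2a$. By \ref{lem:value}, the characters $\WD(\psi_0^2|_{G_{M_0}})$ and $\unr(\gamma^{4f})=\xi|_{W_{M_0}}$ differ by a character of finite order. Choose a Galois CM field $F_1\supseteq F_0$ whose distinguished completion has degree at least $3$ and trivializes this character, and take $\psi_1=\psi_0|_{G_{F_1}}$.
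\end{proof}

We now enlarge the field and spread out the weights, while keeping the same Weil--Deligne representation above $v_1$.

\begin{prop}\label{prop:spread}
Keep the notation of \ref{prop:honda}. Let $B\ge0$, and let $m$ be an odd prime not dividing $[F_1:\Q]$. Then there are a Galois CM field $F\supseteq F_1$, with $T=\Gal(F/F_1)$ cyclic of order $m$, and an anticyclotomic character $\psi$ of $G_F$, such that the following hold.
\begin{enumerate}
\item\label{spread:inf} For every $h\ne1$ in $\Gal(F/\Q)$, the character $\psi/\psi^h$ has infinite order.
\item\label{spread:HT} For every $t\in T$, all Hodge--Tate weights of $\psi\psi^t$ have absolute value greater than $B$, and exactly half of them are negative.
\item\label{spread:local} The place $v_1$ splits completely in $F$. For every $v|v_1$ and every $t\in T$, the character $\WD(\psi\psi^t|_{G_{F_v}})$ is the restriction of $\xi$ to the Weil group of $F_v=F_{1,v_1}$.
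\end{enumerate}
\end{prop}

\begin{proof}
Choose a prime $r\ne\ell$ that splits completely in $\Q(\zeta_m,\ell^{1/m})$, and let $F_2$ be the subfield of $\Q(\zeta_r)$ of degree $m$. It is totally real, and $\ell$ splits completely in it. Put $F=F_1F_2$ and $G=\Gal(F/\Q)=\Gal(F_1/\Q)\times T$. Then $T$ is central in $G$, and $v_1$ splits completely in $F$. Let $\frakl$ be the distinguished prime of $F$ and let $\Delta\subseteq G$ be its decomposition group. We have $|\Delta|\ge3$.

We claim that there is a type $b$ whose coefficients $b_g$ are pairwise distinct and which satisfies $\frakl^b=(1)$. Let $e=|\Delta|^{-1}\sum_{d\in\Delta}d$. The second condition is equivalent to $be=0$. Give $\Q[G]$ the inner product for which $G$ is an orthonormal basis. The orthogonal projection onto the subspace
\[ \mathcal B=\{x\in\Q[G] : cx=-x,\ xe=0\} \]
is $x\mapsto\frac12(1-c)x(1-e)$. Let $g\ne g'$. If the functional $x\mapsto x_g-x_{g'}$ vanished on $\mathcal B$, then
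\[ (1-c)(g-g')=g+cg'-g'-cg \]
would be invariant under right multiplication by $\Delta$. But the set of elements occurring here with positive coefficient is $\{g,cg'\}$, and this cannot be a union of cosets of a group of order at least $3$. So none of these finitely many functionals vanishes on $\mathcal B$. We take $b$ to be an integral point of $\mathcal B$ outside their kernels.

Let $\eta$ be anticyclotomic of type $2b$. The primes above $v_1$ are the $t(\frakl)$ for $t\in T$, and $t(\frakl)^b=t(\frakl^b)=(1)$ because $T$ is central. By \ref{lem:value}, the Weil--Deligne representation of $\eta$ has finite order at each of them. Let $k$ be a positive multiple of all these orders, and set
\[ \psi=\psi_1|_{G_F}\cdot\eta^k. \]
The group $T$ fixes $\psi_1|_{G_F}$ and permutes the places above $v_1$. Part \ref{spread:local} therefore follows from \ref{prop:honda}.

The type $a$ of $\psi$ is the sum of $2kb$ and a type independent of $k$. For $k$ large, any two coefficients of $a$ thus differ by more than $B$. In particular $a\ne ah^{-1}$ for $h\ne1$, which gives part \ref{spread:inf}. The Hodge--Tate weight of $\psi\psi^t$ at $g$ is $a_g+a_{gt}=a_g-a_{cgt}$. Since $ct\ne1$, it has absolute value greater than $B$. It changes sign when $g$ is replaced by $cg$. This proves part \ref{spread:HT}.
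\end{proof}

\subsection{A lower bound for Selmer groups}\label{sec:lower}

\begin{lem}\label{lem:lower}
Let $F$ be a totally imaginary number field, and let $S$ be a finite set of finite places containing those above $p$. Let $W$ be a representation of $\Gal(F(S)/F)$ of geometric origin and weight $0$. Assume that exactly half of the $[F:\Q]\dim W$ Hodge--Tate weights of $W$ are negative. Then
\[ \dim H^1_g(F(S)/F,W)\ge\sum_{v\in S}\delta(W|_{G_{F_v}}). \]
\end{lem}

\begin{proof}
Let $H^\perp\subseteq H^1(F(S)/F,W^\vee(1))$ consist of the classes that are orthogonal to $H^1_g(F_v,W)$ for every $v\in S$. Poitou--Tate duality and the global Euler characteristic formula give the Greenberg--Wiles formula (see \cite[Theorem~8.7.9]{NSW}, and \cite[II, \S2]{FPR} for $p$-adic coefficients):
\begin{multline*}
\dim H^1_g(F(S)/F,W)-\dim H^\perp=\dim H^0(F,W)-\dim H^0(F,W^\vee(1))\\
+\sum_{v\in S}\big(\dim H^1_g(F_v,W)-\dim H^0(F_v,W)\big)-\tfrac12[F:\Q]\dim W.
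\end{multline*}
Since $W^\vee(1)$ has weight $-2$, it has no invariants. By \ref{lem:localdim}, the term at $v$ in the sum is $t(W|_{G_{F_v}})+\delta(W|_{G_{F_v}})$. By hypothesis, the numbers $t(W|_{G_{F_v}})$ add up to $\frac12[F:\Q]\dim W$. The lemma follows.
\end{proof}

\section{The main theorems}\label{sec:main}

\subsection{The main theorem}\label{sec:mainthm}

\begin{thm}\label{thm:main}
Assume that $\WM(p,\ell)$ fails. Then there is an integer $n_0\ge1$ with the following property. For every odd prime $m\nmid n_0$, there is an irreducible orthogonal representation $\rho$ of $G_\Q$, of geometric origin and dimension $mn_0$, such that:
\begin{enumerate}
\item\label{main:generic} $\WD(\rho|_{G_{\Q_\ell}})$ is not generic;
\item\label{main:selmer} $\dim H^1_g(\Q(S)/\Q,\so(\rho))\ge m(m-1)/2$ for every finite set $S$ containing $p$ and the primes at which $\rho$ ramifies.
\end{enumerate}
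\end{thm}

\begin{proof}
Take $\rho_0$, $M$ and $\xi$ from \ref{prop:seed}, and then $F_1$, $v_1$ and $\psi_1$ from \ref{prop:honda}. Put $n_0=[F_1:\Q]\dim\rho_0$. Choose $B$ such that the Hodge--Tate weights of $\rho_0\otimes\rho_0$ lie in $[-B,B]$. Given $m$, let $F$, $T$ and $\psi$ be as in \ref{prop:spread}, let $G=\Gal(F/\Q)$, and define
\[ \rho=\rho_0\otimes\Ind_{G_F}^{G_\Q}\psi. \]
It is of geometric origin, weight $0$ and dimension $mn_0$.

We have $\rho|_{G_F}=\bigoplus_{g\in G}R_g$ with $R_g=\rho_0|_{G_F}\otimes\psi^g$, and $G_\Q$ permutes these summands through left translation on $G$. Each $R_g$ is irreducible, because $\rho_0$ is strongly irreducible. Their determinants are pairwise distinct by part \ref{spread:inf} of \ref{prop:spread}. So $\rho$ is irreducible.

Let $F^+$ be the maximal totally real subfield of $F$, and let $\tilde c\in G_{F^+}$ be a complex conjugation. The induction of $\psi$ to $G_{F^+}$ has a basis $u,\tilde cu$, on which $G_F$ acts by $\psi$ and $\psi^{-1}$. The symmetric form for which these two vectors are isotropic and pair to $1$ is $G_{F^+}$-invariant. Inductions and tensor products of orthogonal representations are orthogonal, so $\rho$ is orthogonal.

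Next we decompose $\so(\rho)\cong\bigwedge^2\rho$. Over $F$ we have
\[ \textstyle\bigwedge^2\rho=\displaystyle\bigoplus_{g}\textstyle\bigwedge^2R_g\ \oplus\ \displaystyle\bigoplus_{\{g,g'\}}R_g\otimes R_{g'}, \]
where the second sum runs over the two-element subsets of $G$. For $t\in T\smallsetminus\{1\}$, the subset $\{1,t\}$ has trivial stabilizer in $G$, since $t$ has odd order. The subsets $\{1,t\}$ and $\{1,t'\}$ lie in the same orbit only if $t'=t^{\pm1}$. Let $T_0$ be a set of representatives for $T\smallsetminus\{1\}$ modulo inversion, so that $|T_0|=(m-1)/2$. Then $\so(\rho)$ has the direct summand
\begin{equation}\label{eqn:summand}
\bigoplus_{t\in T_0}\Ind_{G_F}^{G_\Q}W_t,\qquad W_t=(\rho_0\otimes\rho_0)|_{G_F}\otimes\psi\psi^t.
\end{equation}

Let $v$ be one of the $m$ places of $F$ above $v_1$. Since $\rho_0$ is self-dual, part \ref{spread:local} of \ref{prop:spread} identifies the Weil--Deligne representation of $W_t^\vee(1)$ at $v$ with
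\[ \WD\big((\rho_0\otimes\rho_0)|_{G_{F_{1,v_1}}}\big)\otimes\xi^{-1}(1). \]
By \ref{prop:seed}, this contains the trivial representation. Hence
\begin{equation}\label{eqn:delta}
\delta(W_t|_{G_{F_v}})\ge1\qquad\text{for all } v|v_1 \text{ and } t\in T_0.
\end{equation}
The formation of Weil--Deligne representations commutes with induction. So \eqref{eqn:summand}, \eqref{eqn:delta} and Frobenius reciprocity give $\delta(\ad(\rho)|_{G_{\Q_\ell}})>0$, which is part \ref{main:generic}.

Finally, let $S$ be as in part \ref{main:selmer}. The kernel of $\rho$ lies in $G_F$, so $S$ contains the primes that ramify in $F$. It also contains $\ell$. This is clear if $\ell=p$, and otherwise it holds because the monodromy operator of $\rho_0$ at $\ell$ is nonzero by construction. Denote again by $S$ the set of places of $F$ above it.

By part \ref{spread:HT} of \ref{prop:spread} and the choice of $B$, the Hodge--Tate weights of $W_t$ are all negative for half of the embeddings of $F$, and all positive for the other half. So \ref{lem:lower} and \eqref{eqn:delta} give $\dim H^1_g(F(S)/F,W_t)\ge m$. Shapiro's lemma respects the de Rham condition, and therefore
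\[ \dim H^1_g(\Q(S)/\Q,\so(\rho))\ge\sum_{t\in T_0}\dim H^1_g(F(S)/F,W_t)\ge\frac{m(m-1)}{2}.\qedhere \]
\end{proof}

\subsection{The proofs of Theorems \ref{thm:A}, \ref{thm:B}, and \ref{thm:C}}

\subsubsection{Proof of Theorem \ref{thm:A}}
For $n=mn_0$ with $m\geq3$, we have $m(m-1)/2\ge n^2/(3n_0^2)$. So the theorem follows from \ref{thm:main}, with $C=1/(3n_0^2)$. \hfill\qed

\subsubsection{Proof of Theorem \ref{thm:B}}
Assume \eqref{eqn:conj}. The groups $H^1_f$ vanish because they are contained in the groups $H^1_g$. Since $\so(\rho)$ is a direct summand of $\ad(\rho)$, Theorem~\ref{thm:A} shows that $\WM(p,\ell)$ holds for every $\ell$.

Conversely, assume $\WM(p,\ell)$ for every $\ell$, and let $\rho$ be an irreducible representation of $G_K$ of geometric origin. By \ref{lem:irred}, $\ad(\rho)$ is pure of weight $0$ at every finite place $v$. By \ref{lem:localdim}, $H^1_f(K_v,\ad(\rho))=H^1_g(K_v,\ad(\rho))$ for every such $v$. So the two global Selmer groups coincide, and the vanishing of the smaller one gives \eqref{eqn:conj}. \hfill\qed

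\subsubsection{Proof of Theorem \ref{thm:C}}
Statement \ref{C:WM} implies statement \ref{C:generic} by \ref{lem:irred} and the last assertion of \ref{lem:localdim}. The converse is part \ref{main:generic} of \ref{thm:main}. Statements \ref{C:generic} and \ref{C:smooth} are equivalent because a closed point of the generic fibre is smooth if and only if its Weil--Deligne representation is generic. This is \cite[Proposition~1.2.2]{Allen} for $\ell\ne p$, and \cite[Theorem~D]{Allen} for $\ell=p$. \hfill\qed

\subsection{Varieties over local fields}

The statement $\WM(p,\ell)$ concerns varieties over number fields. When $\ell\ne p$, a standard approximation argument removes this restriction.

\begin{cor}\label{cor:local}
Assume that $\dim H^1_g(\Q(S)/\Q,\so(\rho))=o(n^2)$ as $n\to\infty$, uniformly over the irreducible representations $\rho:G_\Q\to\Or_n(\Qbar_p)$ of geometric origin, with $S$ as in Theorem~\ref{thm:A}. Let $\ell\ne p$, and let $X$ be a smooth projective variety over a finite extension $M$ of $\Q_\ell$. Then the Weil--Deligne representation of $H^i(X_{\overline M},\Qbar_p)$ is pure of weight $i$ for every $i$.
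\end{cor}

\begin{proof}
By Theorem~\ref{thm:A}, $\WM(p,\ell)$ holds. After spreading out, $X$ is the fibre at a point $y\in Y(M)$ of a smooth projective family over a smooth $\Q$-variety $Y$. Since $\ell\ne p$, Kisin's theorem \cite{KisinLocal} shows that the isomorphism class of the $G_M$-representation on the $i$th cohomology of the fibre is a locally constant function on $Y(M)$. The field $M\cap\Qbar$ is henselian and dense in $M$, so the points of $Y$ with values in it are dense in $Y(M)$. We may therefore assume that $y$ is defined over a number field contained in $M$, and then $\WM(p,\ell)$ applies.
\end{proof}

\begin{thebibliography}{AHTW26}

\bibitem[A'C24]{ACampo} L.~A'Campo, \emph{Rigidity of automorphic Galois representations over CM fields}, Int. Math. Res. Not. IMRN (2024).

\bibitem[AHTW26]{AHTW} L.~A'Campo, B.~Hevesi, J.~A. Thorne, and D.~Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.

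\bibitem[All16]{Allen} P.~B. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. \textbf{165} (2016).

\bibitem[BK90]{BK} S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift, Vol.~I, Birkh\"auser, 1990.

\bibitem[dJ96]{deJong} A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[Del71]{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge I}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Gauthier-Villars, 1971.

\bibitem[Del80]{WeilII} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[Fla92]{Flach} M.~Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. \textbf{109} (1992).

\bibitem[FPR94]{FPR} J.-M. Fontaine and B.~Perrin-Riou, \emph{Autour des conjectures de Bloch et Kato: cohomologie galoisienne et valeurs de fonctions $L$}, Motives, Proc. Sympos. Pure Math. \textbf{55}, Amer. Math. Soc., 1994.

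\bibitem[Har09]{Harris} M.~Harris, \emph{Potential automorphy of odd-dimensional symmetric powers of elliptic curves and applications}, Algebra, Arithmetic, and Geometry, Vol.~II, Birkh\"auser, 2009.

\bibitem[Hon68]{Honda} T.~Honda, \emph{Isogeny classes of abelian varieties over finite fields}, J. Math. Soc. Japan \textbf{20} (1968).

\bibitem[IZ26]{IZ} K.~Ito and H.~Zou, \emph{Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.

\bibitem[Jan89]{Jannsen} U.~Jannsen, \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}, Galois Groups over $\Q$, MSRI Publ. \textbf{16}, Springer, 1989.

\bibitem[Kis99]{KisinLocal} M.~Kisin, \emph{Local constancy in $p$-adic families of Galois representations}, Math. Z. \textbf{230} (1999).

\bibitem[Kis04]{KisinGeo} M.~Kisin, \emph{Geometric deformations of modular Galois representations}, Invent. Math. \textbf{157} (2004).

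\bibitem[Mok93]{Mokrane} A.~Mokrane, \emph{La suite spectrale des poids en cohomologie de Hyodo--Kato}, Duke Math. J. \textbf{72} (1993).

\bibitem[NSW08]{NSW} J.~Neukirch, A.~Schmidt, and K.~Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem[NT23]{NT} J.~Newton and J.~A. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[RZ82]{RZ} M.~Rapoport and Th.~Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. \textbf{68} (1982).

\bibitem[Sch88]{Schappacher} N.~Schappacher, \emph{Periods of Hecke Characters}, Lecture Notes in Math. \textbf{1301}, Springer, 1988.

\bibitem[Sch12]{Scholze} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES \textbf{116} (2012).

\bibitem[Ser68]{Serre} J.-P. Serre, \emph{Abelian $\ell$-adic Representations and Elliptic Curves}, Benjamin, 1968.

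\bibitem[Tho22]{Thorne} J.~A. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, Pure Appl. Math. Q. \textbf{18} (2022).

\bibitem[Tsu99]{Tsuji} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. \textbf{137} (1999).

\bibitem[TY07]{TY} R.~Taylor and T.~Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem[Wei56]{Weil} A.~Weil, \emph{On a certain type of characters of the id\`ele-class group of an algebraic number-field}, Proc. Internat. Sympos. Algebraic Number Theory (Tokyo and Nikko, 1955), Science Council of Japan, 1956.

\bibitem[Wil95]{Wiles} A.~Wiles, \emph{Modular elliptic curves and Fermat's last theorem}, Ann. of Math. \textbf{141} (1995).

\end{thebibliography}

\end{document}
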